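\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ib}{\overline{\mathcal{I}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Smoothness of optimal maps]{Smoothness of optimal maps on
non-negatively cross-curved manifolds (symmetric spaces included)}
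\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the distance squared cost on a closed Riemannian manifold, we show that
non-negative cross-curvature forces the optimal map between any two smooth
positive densities to be a smooth diffeomorphism. No hypothesis on the cut locus
is needed. This proves, for closed manifolds, the regularity conjecture of Kim
and McCann. We also show that every compact symmetric space, of any rank, is
non-negatively cross-curved, so the result covers compact Lie groups, normal
homogeneous spaces and biquotients. Finally, the necessary condition {\bf A3w} of
Ma, Trudinger and Wang is shown to be sufficient for smoothness on every closed
surface, and in dimension $n$ whenever conjugate cut points have multiplicity
less than $n/2$.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the relation between the curvature of a Riemannian
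manifold and the smoothness of its optimal maps. Villani's book \cite{V} contains
the background from optimal transportation, and Helgason's \cite{H} the facts we
use about symmetric spaces.

\subsection{Background: cross-curvature and the cut locus}
Let $M$ be a smooth, connected, complete Riemannian manifold of dimension
$n\ge2$, and let $c=\frac12\dist^2$. When $M$ is closed and $\rho,\bar\rho$ are
probability densities, McCann \cite{M} showed that a unique map $T$ minimizes
$\int c(x,T(x))\rho(x)\,dx$ among the maps pushing $\rho$ forward to $\bar\rho$,
and that $T(x)=\exp_x\nabla u(x)$ for a potential $u$. We say that $M$ \emph{has
smooth transport} if $T$ is a $C^\infty$ diffeomorphism whenever $\rho$ and
$\bar\rho$ are positive and $C^\infty$.

Let $\I\subset TM$ be the open set of $(x,p)$ for which the geodesic $\exp_x(tp)$
minimizes beyond $t=1$. Its fibers are the injectivity domains. Its closure $\Ib$
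consists of the vectors whose geodesics minimize on $[0,1]$. For $(x,p)\in\I$ let
$H(x,p)$ be the Hessian of $c(\cdot,\exp_xp)$ at $x$, viewed as an endomorphism
of $T_xM$. Throughout, a vector subscript denotes differentiation in the fiber
variable: $H_\xi$ and $H_{\xi\xi}$ are the first two derivatives of
$H(x,p+t\xi)$ at $t=0$. In particular $H_p$ is the radial derivative.

\begin{definition}[\bf curvature conditions]
For $(x,p)\in\I$ and $\eta,\xi\in T_xM$ put
\[
\fS(\eta,\xi)=-\ip{H_{\xi\xi}\eta}{\eta}.
\]
The manifold is \emph{non-negatively cross-curved} if $\fS\ge0$. It satisfies
{\bf A3w} if $\fS(\eta,\xi)\ge0$ whenever $\eta\perp\xi$. It satisfies the
\emph{controlled} condition {\bf A3c} if, for some constant $C$,
\begin{equation}\label{A3c}
\fS(\eta,\xi)\ge-C\,|\ip{\eta}{\xi}|\,|\xi|\,(|\eta|+|H\eta|)
\qquad\text{on all of }\I .
\end{equation}
\end{definition}

The quantity $2\fS(\eta,\xi)$ is the cross-curvature of $\eta$ and
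$d_p\exp_x(\xi)$ in the sense of Kim and McCann \cite[Lemma 2.5]{KM}.
Non-negative cross-curvature implies {\bf A3c}, as do the conditions MTW$(K,C)$,
$K\ge0$, $C<\infty$, of Loeper and Villani \cite{LV}. In turn {\bf A3c} implies
{\bf A3w}. The last condition comes from Ma, Trudinger and Wang
\cite{MTW,TW}. Loeper \cite{L} showed that it implies non-negative sectional
curvature, and that when it fails there are smooth positive densities with a
discontinuous optimal map; for the manifold setting see also
\cite[Chapter 12]{V} and \cite{FRV}.

Kim and McCann \cite[Theorem 1.2]{KM} proved that round spheres are
non-negatively cross-curved, and that this property passes to products and to
Riemannian submersion quotients. They conjectured that optimal maps are regular
on the resulting manifolds. Delano\"e and Rouvi\`ere \cite{DR} extended the
curvature inequality to the compact symmetric spaces of rank one.

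Smooth transport has been established for flat tori \cite{Co}, round spheres
\cite{L2}, complex projective spaces \cite{KM}, and products of round spheres
\cite{FKM}. Loeper and Villani \cite{LV} obtained it under a strict form of
{\bf A3w} together with restrictions on conjugate cut points. For rank one
symmetric spaces and nearly round metrics see Delano\"e \cite{D}, Delano\"e and
Ge \cite{DG}, and Ge and Ye \cite{GY}. Continuity is now understood in general.
Two recent preprints of OpenAI \cite{O1,O2} show that {\bf A3w} on a closed
manifold implies convexity of the injectivity domains (proved in the nonfocal
case in \cite{FGR}) and bi-H\"older continuity of optimal maps between densities
bounded above and below. These results allow $T(x)$ to be conjugate to $x$. At
such pairs $H$ is infinite and the local regularity theory does not apply, so
smoothness requires that they be excluded.

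\subsection{Main results}
The \emph{multiplicity} of $(x,p)\in\Ib$ is $\dim\ker d_p\exp_x$.

\begin{theorem}[\bf Symmetric spaces, and smoothness of optimal maps]
\label{T:main}\mbox{}

\noindent 1) Every complete locally symmetric space of non-negative sectional
curvature is non-negatively cross-curved.

\noindent 2) Every closed non-negatively cross-curved manifold has smooth
transport. More generally, so does every closed manifold satisfying {\bf A3c}.

\noindent 3) Let $M$ be closed. Assume that $n=2$, or that every $(x,p)\in\Ib$
has multiplicity less than $n/2$. Then $M$ has smooth transport if and only if it
satisfies {\bf A3w}.

\noindent In 2), and in 3) under {\bf A3w}, the Lipschitz constant of $T$ is
bounded above, and the distance from its graph to the cut locus is bounded below,
in terms of $M$ and the $C^2$ norms of $\log\rho$ and $\log\bar\rho$.
\end{theorem}

\begin{proof}
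Assertion 1) is Theorem~\ref{T:symmetric}. The necessity of {\bf A3w} in 3) is
Loeper's result recalled above. Everything else is proved in
Section~\ref{S:regularity}.
\end{proof}

Combining 1) and 2) with \cite[Theorem 1.2]{KM} gives the following.

\begin{corollary}[\bf New examples]
Let $M$ be closed and be the base of a Riemannian submersion from a finite
product, each factor of which is a complete non-negatively cross-curved manifold,
for instance a symmetric space of non-negative curvature. Then $M$ is
non-negatively cross-curved and has smooth transport. This applies to all compact
symmetric spaces, to compact Lie groups with bi-invariant metrics, and to their
homogeneous spaces and biquotients with the induced metrics.
\end{corollary}

Among these are $SO(m)$, $U(m)$, the Grassmann, Stiefel and flag manifolds, and
the exotic sphere of Gromoll and Meyer \cite{GM}. Every closed manifold in the
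conjecture of \cite{KM} is also covered.

\begin{remark}[\bf What remains open]
One would like to know that {\bf A3w} alone implies smooth transport. We do not
prove this. A counterexample would have $n\ge3$, would violate \eqref{A3c}, and
would contain a minimizing geodesic of multiplicity at least $n/2$.
\end{remark}

We use the continuity method, in the form developed for this problem by
Delano\"e \cite{D}. The main step is a second derivative estimate of Pogorelov
type, as in Trudinger and Wang \cite{TW}. What is new is that its constant does
not depend on the distance to the conjugate locus, so that avoidance of the cut
locus comes out as a consequence. The estimate relies on shortening geodesics to
move away from conjugate points. Radial shortening, and a factorization of
$d\exp$ close to Lemma~\ref{L:N}, are also used in \cite{O2}. Our proofs do not
depend on the results of \cite{O1,O2}.

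Section~\ref{S:pre} rewrites the equation in terms of a matrix which stays smooth
at conjugate points. Section~\ref{S:tame} shows that the curvature conditions
improve themselves near such points, and Section~\ref{S:estimate} deduces the
second derivative estimate. Surfaces need the extra argument of
Section~\ref{S:surfaces}. Section~\ref{S:regularity} concludes the proof of
smoothness, and Section~\ref{S:symmetric} computes the cross-curvature of
symmetric spaces.

\section{Preliminaries}\label{S:pre}
In Sections~\ref{S:pre}--\ref{S:regularity}, $M$ is closed and satisfies
{\bf A3w}. Then $\Ib$ is compact, and $H\le1$ by Hessian comparison. (Scalars
stand for multiples of the identity.) On $\I$ define
\[
B=2-H\ge1,\qquad N=B^{-1},\qquad\text{so that}\quad 0<N\le1,\quad Np=p .
\]
For $(x,p)\in TM$, write the Jacobi field along $\exp_x(tp)$ with initial value
$\eta$ and initial derivative $\xi$ as $\cC(t)\eta+\cS(t)\xi$, in a parallel
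frame. Abbreviate $\cC=\cC(1)$ and $\cS=\cS(1)=d_p\exp_x$. On $\I$ we have
$H=\cS^{-1}\cC$.

\begin{lemma}[\bf $N$ is smooth at conjugate points]\label{L:N}
The matrix $G=2\cS-\cC$ has positive determinant on $\Ib$, and $N=G^{-1}\cS$
extends smoothly to a neighborhood of $\Ib$. There is $a_0>0$ such that, on $\I$,
\begin{gather}
N_p=2N^2-N-\Gamma,\qquad \Gamma:=(G^*G)^{-1}\ge a_0,\label{radial}\\
N(x,(1-\tau)p)\ge(1-\tau)\big(N(x,p)+a_0\tau\big)\qquad(0\le\tau<1).\label{shorten}
\end{gather}
\end{lemma}

\begin{proof}
On $\I$ we have $G=\cS B$, so $\det G>0$, $\cS=GN$ and $\cC=G(2N-1)$. Hence
$\cC\cC^*+\cS\cS^*\le2GG^*$, and this persists on $\Ib$. The left side is
positive definite, because a Jacobi field can take any value at $t=1$. So $G$ is
invertible on $\Ib$, which gives the extension and the constant $a_0$.

The Wronskian identities $\cS^*\cS'=\cS'^*\cS$ and $\cS^*\cC'-\cS'^*\cC=-1$ give
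$(\cS^{-1}\cC)'=-(\cS^*\cS)^{-1}$. Since $H(x,tp)=t\,\cS(t)^{-1}\cC(t)$, we get
$H_p=H-(\cS^*\cS)^{-1}$. Then $N_p=NH_pN$ yields \eqref{radial}. In particular
$N_p\le N-a_0$, that is, $\frac{d}{dt}\big(N(x,tp)/t\big)\le-a_0/t^2$.
Integration over $[1-\tau,1]$ gives $N(x,(1-\tau)p)\ge(1-\tau)N(x,p)+a_0\tau$,
hence \eqref{shorten}.
\end{proof}

Thus all derivatives of $N$ are bounded on $\I$, and the multiplicity of a point
of $\Ib$ is $\dim\ker N$. Differentiating $B=N^{-1}$ twice gives
\begin{equation}\label{SN}
\fS(N\zeta,\xi)=2\ip{N^{-1}N_\xi\zeta}{N_\xi\zeta}-\ip{N_{\xi\xi}\zeta}{\zeta}.
\end{equation}

We detect the cut locus by the following result of Cordero-Erausquin, McCann and
Schmuckenschl\"ager \cite[Proposition 2.5]{CMS}.

\begin{lemma}[\bf Failure of semiconvexity at cut points]\label{L:CMS}
If $y$ is a cut point of $x$, then
\[
\inf_{0<|v|<1}\frac{c(\exp_xv,y)+c(\exp_x(-v),y)-2c(x,y)}{|v|^2}=-\infty .
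\]
\end{lemma}

Call $u\in C^2(M)$ \emph{admissible} if $(x,\nabla u(x))\in\I$ and
$W:=\nabla^2u+H(x,\nabla u)>0$ for all $x$. The map $T=\exp\nabla u$ then has
differential $dT=\cC+\cS\nabla^2u=GNW$. The next lemma is known (compare
\cite{D}); we include the short proof.

\begin{lemma}[\bf Admissible potentials are optimal]\label{L:admissible}
If $u$ is admissible, then $T$ is a $C^1$ diffeomorphism, and for every $x$ the
function $u+c(\cdot,T(x))$ attains its minimum over $M$ at $x$. Consequently $T$
is the optimal map from any density to its image.
\end{lemma}

\begin{proof}
The local diffeomorphism $T$ is a covering map homotopic to the identity, so it
has one sheet. Given $y$, let $x$ minimize $u+c(\cdot,y)$. By Lemma~\ref{L:CMS},
$y$ is not a cut point of $x$. The first order condition then reads $y=T(x)$, so
$x=T^{-1}(y)$. With $\bar u(y)=-\min(u+c(\cdot,y))$ we have
$u(x)+\bar u(y)+c(x,y)\ge0$, with equality on the graph of $T$. Integrating this
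inequality proves optimality.
\end{proof}

For smooth positive probability densities $\rho,\bar\rho$, a \emph{solution} will
mean a smooth admissible $u$ with $\bar\rho(T)\det dT=\rho$. Equivalently,
\begin{equation}\label{MA}
\log\det W+\log\det N=f,\qquad
f(x,p):=\log\frac{\rho(x)}{\bar\rho(\exp_xp)\det G(x,p)},
\end{equation}
where $N$ and $f$ are evaluated at $p=\nabla u(x)$. The $C^2$ norm of $f$ on
$\Ib$ is controlled by $M$ and any bound
\[
\Lambda\ge\|\log\rho\|_{C^2}+\|\log\bar\rho\|_{C^2}.
\]
Put $U=\nabla^2u+2$, so that $W=U-B$, and put $Z=B+BW^{-1}B$. The first variation
of the left side of \eqref{MA} is $\tr(W^{-1}\dot U)+\tr(Z\dot N)$. The
linearized operator is therefore
\begin{equation}\label{linearized}
\cL\varphi=\tr(W^{-1}\nabla^2\varphi)+\tr(ZN_{\nabla\varphi})-f_{\nabla\varphi}.
\end{equation}

\section{Conjugate points and cross-curvature}\label{S:tame}
By \eqref{SN}, the curvature conditions bound $N_{\xi\xi}$ above by a quadratic
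expression involving the singular matrix $N^{-1}$. We show that $N^{-1}$ may be
replaced by $(N+s)^{-1}$ at a cost of $O(s)$. For $s>0$ write
\[
Q_s(m)=2\ip{(N+s)^{-1}m}{m}.
\]
The formula $\ip{P^{-1}m}{m}=\max_v\,(2\ip{m}{v}-\ip{Pv}{v})$, valid for $P>0$,
shows that
\begin{equation}\label{subadd}
Q_{2s}(m+m')\le Q_s(m)+2|m'|^2/s .
\end{equation}

\begin{definition}[\bf tame sets]
A subset of $\I$ is \emph{tame}, with constant $C_0$, if at each of its points
\begin{equation}\label{tame}
\ip{N_{\xi\xi}\zeta}{\zeta}\le Q_s(N_\xi\zeta)+C_0s
\end{equation}
for all unit vectors $\xi,\zeta$ and all $s>0$ with $s\ge|\ip{N\xi}{\zeta}|$.
\end{definition}

Since $N_{\xi\xi}$ is bounded, it suffices to check \eqref{tame} for $s$ below
any fixed threshold.

\begin{lemma}[\bf Shortening the geodesic]\label{L:shift}
Let $(x,p)\in\I$, $0<\tau\le\frac12$ and $|\xi|,|\zeta|\le K$. Let a tilde denote
evaluation at $(x,(1-\tau)p)$. If $\tilde\fS(\tilde N\zeta,\xi)\ge-K\tau$ and
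$|m-N_\xi\zeta|\le K\tau$, then
\[
\ip{N_{\xi\xi}\zeta}{\zeta}\le Q_{a_0\tau/2}(m)+C\tau,
\]
where $C$ depends only on $M$ and $K$.
\end{lemma}

\begin{proof}
By \eqref{SN} and \eqref{shorten},
$(1-\tau)\ip{\tilde N_{\xi\xi}\zeta}{\zeta}\le Q_{a_0\tau}(\tilde N_\xi\zeta)+K\tau$.
Now $\tilde N_{\xi\xi}=N_{\xi\xi}+O(\tau)$ and $\tilde N_\xi\zeta=m+O(\tau)$.
Apply \eqref{subadd}.
\end{proof}

\begin{theorem}[\bf Curvature implies tameness]\label{T:tame}\mbox{}

\noindent 1) If {\bf A3c} holds, then $\I$ is tame.

\noindent 2) Assume only {\bf A3w}, and let $\delta>0$. The set of points of $\I$
at which $N$ has fewer than $n/2$ eigenvalues below $\delta$ is tame, with a
constant depending on $M$ and $\delta$.
\end{theorem}

\begin{proof}
Let $\xi,\zeta,s$ be as in \eqref{tame}, with $s$ small, and put
$\tau_0=2s/a_0$. Then
\begin{equation}\label{nearlyorth}
|\ip{N(x,(1-\tau_0)p)\xi}{\zeta}|\le Cs .
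\end{equation}

1) We have $|N\zeta|+|HN\zeta|\le2$ on $\I$, since $HN=2N-1$. So \eqref{A3c} and
\eqref{nearlyorth} give the hypothesis of Lemma~\ref{L:shift} with $\tau=\tau_0$
and $m=N_\xi\zeta$. Its conclusion is \eqref{tame}.

2) Constants may now depend on $\delta$. The plan is to reach orthogonal pairs by
moving $(\xi,\zeta)$ in two opposite directions, and then to interpolate. Let $F$
be the sum of the eigenspaces of $N(x,p)$ with eigenvalue at least $\delta$.
Since $\dim F>\dim F^\perp$, there is a unit vector $\alpha\in F$ with
\[
m_1:=N_\alpha\zeta-N_\xi\alpha\in F .
\]
For $|t|\le6/\delta$ and a small constant $\varepsilon>0$, set
\begin{gather*}
\xi^t=\xi+t\alpha,\qquad\zeta^t=\zeta-t\alpha,\qquad\tau(t)=\tau_0+\varepsilon t^2,\\
\phi(t)=\ip{N(x,(1-\tau(t))p)\,\xi^t}{\zeta^t}.
\end{gather*}
Replacing $\zeta$ by $-\zeta$ before choosing $\alpha$, we may assume
$0\le\phi(0)\le Cs$. We have $|\phi'(0)|\le2$ and
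$\phi''=-2\ip{N\alpha}{\alpha}+O(s+\varepsilon)$. Fix $\varepsilon$ and the
threshold for $s$ so small that $\tau\le\frac12$, $\phi''\le-\delta$ and
$\phi(0)<6/\delta$. Then $\phi(\pm6/\delta)<0$. Hence $\phi$ has zeros
$t_-\le0\le t_+$ (both taken to be $0$ if $\phi(0)=0$), and uniform concavity
gives
\[
|t_-t_+|\le2\phi(0)/\delta\le Cs .
\]
Put $m(t)=N_\xi\zeta+tm_1$. Then
$|m(t)-N_{\xi^t}\zeta^t|=t^2|N_\alpha\alpha|\le C\tau(t)$. At $t=t_\pm$, condition
{\bf A3w} applies at $(x,(1-\tau(t))p)$ to the orthogonal vectors
$\tilde N\zeta^t$ and $\xi^t$. Since $Q_{a_0\tau(t)/2}\le Q_s$,
Lemma~\ref{L:shift} provides $C_1$ such that
\[
g(t):=Q_s(m(t))-\ip{N_{\xi^t\xi^t}\zeta^t}{\zeta^t}+C_1\tau(t)
\]
is non-negative at $t_\pm$. Because $m_1\in F$, we have $Q_s(m_1)\le C$, so
$g''\le C$ uniformly in $s$. Therefore $g(0)\ge-C|t_-t_+|\ge-Cs$, which is
\eqref{tame}.
\end{proof}

\section{A global second derivative estimate}\label{S:estimate}

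\begin{theorem}[\bf Hessian bound up to the conjugate locus]\label{T:C2}
Let $u$ be a solution such that the graph of $\nabla u$ is tame with constant
$C_0$. Then $|\nabla^2u|\le C$, where $C$ depends only on $M$, $C_0$ and
$\Lambda$.
\end{theorem}

\begin{proof}
All constants below depend only on $M,C_0,\Lambda$. Since $U>B\ge1$, it suffices
to bound $U$ above. Errors will be measured against
\[
E:=\tr(UW^{-1}U)=\tr U+\tr Z .
\]
We use freely that $\tr Z\ge n+\tr W^{-1}$ and
$|\nabla u|\le\operatorname{diam}M$.

\subsection*{Step 1: a global barrier}
We have $\tr(ZN)=n+\tr(W^{-1}B)$ and $\tr(ZN^2)=\tr N+\tr W^{-1}$. Inserting
$\nabla^2u=W+B-2$ and \eqref{radial} into \eqref{linearized} gives
\[
\cL u=2\tr N-\tr(Z\Gamma)-f_p\le C-a_0\tr Z .
\]
Next let $\psi=\frac12|\nabla u|^2$. Then $\nabla\psi=(\nabla^2u)p$ and
$\nabla^2\psi=(U-2)^2+\nabla_pU+O(1)$, where $\nabla_pU$ is the covariant
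derivative on $M$ in the direction $p=\nabla u$. Differentiating \eqref{MA} in
this direction gives
\[
\tr(W^{-1}\nabla_pU)+\tr(ZN_{\nabla\psi})-f_{\nabla\psi}=O(\tr Z).
\]
As $(U-2)^2\ge\frac12U^2-4$, it follows that $\cL\psi\ge\frac12E-C\tr Z$. So for a
suitable constant $K$, the function $\Phi=2\psi-Ku$ has bounded oscillation and
satisfies
\begin{equation}\label{barrier}
\cL\Phi\ge E-C .
\end{equation}

\subsection*{Step 2: differentiating the equation twice}
Fix any $x_0\in M$. Let $\lambda>1$ be the largest eigenvalue of $U(x_0)$ and $e$
a unit eigenvector. Extend $e$ by parallel transport along geodesics from $x_0$,
and put $w=\ip{Ue}{e}$. In Steps 2--4 we prove that
\begin{equation}\label{goal}
\cL\log w\ge-CE\qquad\text{at }x_0 .
\end{equation}
Primes denote covariant derivatives at $x_0$ along the geodesic with velocity
$e$. Commuting covariant derivatives gives
\begin{equation}\label{commute}
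\nabla w=U'e+r,\quad\text{with } |r|\le C,\ r\perp e,\qquad
\nabla^2w=U''+O(\lambda).
\end{equation}
Along the geodesic, $p=\nabla u$ satisfies $p'=(\lambda-2)e$ and $p''=U'e$.
Writing $X=N'$, we obtain from Lemma~\ref{L:N}
\begin{equation}\label{chain}
X=\lambda N_e+O(1),\quad N''=\lambda^2N_{ee}+N_{\nabla w}+O(\lambda),\quad
f''=f_{\nabla w}+O(\lambda^2).
\end{equation}
Also $W'=U'+BXB$ and $W''=U''+BN''B-2BXBXB$. The second derivative of \eqref{MA}
is thus
\begin{multline*}
\tr(W^{-1}U'')+\tr(ZN'')-f''\\
=\tr\big((W^{-1}W')^2\big)+2\tr(W^{-1}BXBXB)+\tr\big((BX)^2\big).
\end{multline*}
Put $\omega=\ip{We}{e}$ and $\beta=\ip{Be}{e}$, so that $\omega+\beta=\lambda$.
Choose a basis with $\ip{W\eta_a}{\eta_b}=\delta_{ab}$ and
$\eta_1=e/\sqrt\omega$, and let $\zeta_a=B\eta_a$. Then
$W^{-1}=\sum\eta_a\otimes\eta_a$ and $Z=B+\sum\zeta_a\otimes\zeta_a$. Using
\eqref{commute}, \eqref{chain} and $\lambda\le E$, we arrive at
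\begin{equation}\label{Lw}
\cL w\ge J_1+J_2+J_3-C\lambda E,
\end{equation}
where
\begin{align*}
J_1&=\tr\big((BX)^2\big)-\lambda^2\tr(BN_{ee}),\\
J_2&=\sum_a\Big(2\ip{BX\zeta_a}{X\zeta_a}-\lambda^2\ip{N_{ee}\zeta_a}{\zeta_a}\Big),\\
J_3&=\sum_{a,b}\ip{W'\eta_a}{\eta_b}^2 .
\end{align*}

\subsection*{Step 3: using tameness}
Suppose $s\ge1/\lambda$ and $|\ip{Ne}{\zeta}|\le s|\zeta|$. Apply \eqref{tame}
with $2s$ in place of $s$, and then \eqref{subadd} with
$\lambda N_e\zeta=X\zeta+O(|\zeta|)$. Since $1/s\le\lambda^2s$, this gives
\begin{equation}\label{tameX}
\lambda^2\ip{N_{ee}\zeta}{\zeta}\le Q_s(X\zeta)+C\lambda^2s|\zeta|^2 .
\end{equation}

To estimate $J_1$, take an orthonormal eigenbasis $v_i$ of $N$, with eigenvalues
$\nu_i$. We have $\nu_i\ge1/\lambda$ because $B\le U\le\lambda$. So \eqref{tameX}
applies with $\zeta=v_i$ and $s=\nu_i$. Symmetrizing in $i,j$, we get
\[
\lambda^2\tr(BN_{ee})\le\sum_{i,j}\frac{2X_{ij}^2}{\nu_i(\nu_i+\nu_j)}+C\lambda^2
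=\sum_{i,j}\frac{X_{ij}^2}{\nu_i\nu_j}+C\lambda^2 .
\]
The last sum is $\tr((BX)^2)$, so
\begin{equation}\label{J1}
J_1\ge-C\lambda E .
\end{equation}

To estimate $J_2$, take $s_1=1/\beta$ and $s_a=2/\lambda$ for $a>1$. These are at
least $1/\lambda$. They are allowed in \eqref{tameX} for $\zeta=\zeta_a$. Indeed
$|Be|\ge\beta$ gives $\ip{Ne}{\zeta_1}=\omega^{-1/2}\le s_1|\zeta_1|$, while for
$a>1$ the relation $\ip{We}{\eta_a}=0$ gives
\[
\ip{Ne}{\zeta_a}=\ip{e}{\eta_a}=\lambda^{-1}\ip{(W+B)e}{\eta_a}
=\lambda^{-1}\ip{e}{\zeta_a}.
\]
The total error $C\lambda^2\sum s_a|\zeta_a|^2$ is at most $C\lambda E$. To see
this, use $\sum|\zeta_a|^2\le\tr Z$ and $|Be|^2\le\lambda\beta$, the latter giving
\[
s_1|\zeta_1|^2=\frac{|Be|^2}{\omega\beta}
=\frac1\lambda\Big(\frac{|Be|^2}{\omega}+\frac{|Be|^2}{\beta}\Big)
\le\frac{|\zeta_1|^2}{\lambda}+1 .
\]
Moreover $B-(N+s)^{-1}=B(B+1/s)^{-1}B$, so by the Cauchy--Schwarz inequality
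\[
2\ip{Bm}{m}-Q_s(m)\ge\frac{2\ip{Be}{m}^2}{\beta+1/s}.
\]
With $d_a=\ip{Be}{X\zeta_a}$, we conclude that
\begin{equation}\label{J2}
J_2\ge\frac{d_1^2}{\beta}+\sum_{a>1}\frac{d_a^2}{\beta/2+\lambda/4}-C\lambda E .
\end{equation}

\subsection*{Step 4: the gradient term}
Put $h_a=\ip{W'e}{\eta_a}$ and $r_a=\ip{r}{\eta_a}$. Keeping only the terms of
$J_3$ with $a=1$ or $b=1$ gives
\begin{equation}\label{J3}
J_3\ge\frac{h_1^2}{\omega}+\sum_{a>1}\frac{h_a^2}{\omega/2}.
\end{equation}
By \eqref{commute} and $U'=W'-BXB$ we have $\ip{\nabla w}{\eta_a}=h_a-d_a+r_a$,
with $r_1=0$ and $\sum r_a^2\le C\tr W^{-1}$. The Cauchy--Schwarz inequality
gives
\begin{align*}
\frac{(h_1-d_1)^2}{\lambda}&\le\frac{h_1^2}{\omega}+\frac{d_1^2}{\beta},\\
\frac{(h_a-d_a+r_a)^2}{\lambda}
&\le\frac{h_a^2}{\omega/2}+\frac{d_a^2}{\beta/2+\lambda/4}+\frac{r_a^2}{\lambda/4},
\end{align*}
since in each line the denominators on the right add up to $\lambda$. Together
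with \eqref{Lw}, \eqref{J1}, \eqref{J2} and \eqref{J3}, this yields
\[
\cL w\ge\lambda^{-1}\ip{W^{-1}\nabla w}{\nabla w}-C\lambda E .
\]
As $w(x_0)=\lambda$, this is \eqref{goal}.

\subsection*{Step 5: the maximum principle}
Let $A$ exceed the constant in \eqref{goal} by $1$, and let $x_0$ maximize
$\log\lambda_{\max}(U)+A\Phi$. Then $\log w+A\Phi$ has a local maximum at $x_0$.
There $0\ge\cL(\log w+A\Phi)\ge E-C$, by \eqref{barrier} and \eqref{goal}. So
$\lambda_{\max}(U(x_0))\le C$. Since $\Phi$ has bounded oscillation, $U\le C$ on
$M$.
\end{proof}

\section{Optimal maps on surfaces avoid conjugate points}\label{S:surfaces}
When $n=2$, Theorem~\ref{T:tame}(2) gives no information near conjugate points.
We keep solutions away from them by applying the maximum principle to a function
of $\nabla u$, in the spirit of Delano\"e and Loeper \cite{DL} and of \cite{D}.

Let $\iota(x,p)=(\gamma(1),-\dot\gamma(1))$, where $\gamma(t)=\exp_x(tp)$. This
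involution of $TM\cong T^*M$ preserves $\I$ and reverses the symplectic form. If
$u$ is a solution, the function $\bar u$ in the proof of
Lemma~\ref{L:admissible} is smooth, and $\bar u+c(x,\cdot)$ is minimal at $T(x)$.
Hence $\iota$ maps the graph of $\nabla u$ to that of $\nabla\bar u$, and
$\nabla^2\bar u+H(\cdot,\nabla\bar u)\ge0$. For a function $D$ on $TM$, let
$\partial D$ denote its gradient along the fiber. Write
$\dv_\rho V=\rho^{-1}\dv(\rho V)$.

\begin{lemma}[\bf A divergence identity]\label{L:div}
Let $u$ be a solution, let $D$ be smooth on an open subset of $TM$, and put
$\bar D=D\circ\iota$. Then, wherever the terms are defined,
\[
\cL\big[D(\cdot,\nabla u)\big]=\dv_\rho\big[\partial D(\cdot,\nabla u)\big]
+\dv_{\bar\rho}\big[\partial\bar D(\cdot,\nabla\bar u)\big]\circ T .
\]
\end{lemma}

\begin{proof}
Locally and for small $t$, the Hamiltonian flow of $D$ carries the graph of
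$\nabla u$ to that of $\nabla u^t$, where $\frac{d}{dt}u^t=-D(\cdot,\nabla u^t)$.
Its conjugate by $\iota$ is the flow of $-\bar D$. So $T^t=\exp\nabla u^t$
satisfies $T^t\circ\chi^t=\bar\chi^t\circ T$, where $\chi^0$ and $\bar\chi^0$ are
the identity and their initial velocities are $\partial D(\cdot,\nabla u)$ and
$-\partial\bar D(\cdot,\nabla\bar u)$. Take the logarithms of the Jacobians,
relative to $\rho$ in the source and $\bar\rho$ in the target, and differentiate
at $t=0$. The logarithmic Jacobian of $T^t$ vanishes identically at $t=0$, and
its derivative is $-\cL[D(\cdot,\nabla u)]$. The identity follows.
\end{proof}

For the rest of this section $n=2$. Choose an orientation locally, let $\perp$
denote rotation by $\pi/2$, and use the angle $\theta$ and $\sigma=\log|p|$ as
fiber coordinates. Subscripts $\theta,\sigma$ denote partial derivatives. Let
$z(t)\dot\gamma(t)^\perp$ be the Jacobi field with $z(0)=0$ and $z'(0)=1$. Put
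\[
j=z(1)=\det G\det N,\qquad\mu=-z'(1),\qquad\cZ=\Ib\cap\{j=0\}.
\]
The functions $j$ and $\mu$ are smooth on $TM$, and $j_\sigma=-\mu-j$. The set
$\cZ$ is compact and $\iota$-invariant. On it $\mu>0$, because $t=1$ is the first
positive zero of $z$.

\begin{lemma}[\bf Angular derivative of the Jacobian]\label{L:angular}
We have $j_\theta=0$ on $\cZ$. At all points of $\I$ sufficiently near $\cZ$,
$j_\theta^2\le5\mu j$.
\end{lemma}

\begin{proof}
We first extract the consequence of minimality. Take $(x,p)\in\Ib$ near $\cZ$.
Let $\gamma^\theta$ be the geodesic whose initial velocity is $p$ rotated by
$\theta$, and let $j(\theta)$ be the corresponding value of $j$. The function
$P(\theta,\vartheta)=2c(\gamma^\theta(\frac12),\gamma^\vartheta(1))$ is smooth
for small angles, and the triangle inequality gives
$P(\theta,0)\ge|p|^2/4=P(\theta,\theta)$. Its derivative is
\[
\partial_\vartheta P=j(\vartheta)\Psi,\qquad
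\Psi=\big\langle2\nabla_yc\big(\gamma^\theta(\tfrac12),\gamma^\vartheta(1)\big),
\dot\gamma^\vartheta(1)^\perp\big\rangle .
\]
At $\vartheta=\theta$ the gradient $2\nabla_yc$ equals $\dot\gamma^\theta(1)$, and
the covariant derivative of $\dot\gamma^\vartheta(1)^\perp$ in $\vartheta$ equals
$\mu\dot\gamma^\theta(1)$. So there $\Psi=0$ and
$\partial_\vartheta\Psi=\mu|p|^2+O(|j|)$. Hence
\begin{equation}\label{minimal}
\int_0^\theta(\theta-\vartheta)\,\Theta\,j(\vartheta)\,d\vartheta\ge0,
\end{equation}
where $\Theta=\Psi/(\vartheta-\theta)$ is continuous in $(x,p,\theta,\vartheta)$
and positive on $\cZ\times\{(0,0)\}$. Taking small $\theta$ of both signs shows
that $j_\theta=0$ on $\cZ$.

Suppose now that $j_\theta^2>5\mu j$ along a sequence in $\I$ converging to a
point of $\cZ$. Then $\varepsilon:=j_\theta/\mu$ is nonzero and tends to $0$.
Along a subsequence, $j/(\mu\varepsilon^2)\to b\in[0,\frac15]$ and
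$j_{\theta\theta}/\mu\to\kappa$. Taylor's formula gives
$j(\varepsilon t)/(\mu\varepsilon^2)\to b+t+\kappa t^2/2$. So \eqref{minimal}
with $\theta=\varepsilon t$ implies
\[
\frac b2+\frac t6+\frac{\kappa t^2}{24}\ge0\qquad\text{for all }t\in\R .
\]
Thus $b\kappa\ge\frac13$, and in particular $b>0$ and $\kappa>1$.

Since $0<b<\frac14$, there is $q\in(0,1)$ with $q(1-q)=b$. We test {\bf A3w} on
the orthogonal vectors $\xi=p^\perp+\varepsilon qp$ and
$\eta=p-\varepsilon qp^\perp$. Along the line $p(t)=p+\varepsilon t\xi$, the angle
changes by $\varepsilon t+O(|\varepsilon|^3)$ and $\sigma$ changes by
$\varepsilon^2(qt+t^2/2)+O(\varepsilon^4)$. Therefore, in $C^2$ near $t=0$,
\[
\frac{j(x,p(t))}{\mu\varepsilon^2}\to d(t):=b+(1-q)t+\frac{\kappa-1}2t^2,\qquad
\frac{\ip{\eta}{p(t)^\perp}}{\varepsilon|p|^2}\to-(t+q).
\]
The eigenvalues of $B$ are $1$ on $p$ and $\det G/j$ on $p^\perp$. So
\[
\ip{B(x,p(t))\eta}{\eta}-|\eta|^2
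=\Big(\frac{\det G}{j}-1\Big)\frac{\ip{\eta}{p(t)^\perp}^2}{|p(t)|^2},
\]
and the right side converges in $C^2$ near $t=0$ to a positive multiple of
$(t+q)^2/d(t)$. The second derivative of the left side at $0$ is
$\varepsilon^2\fS(\eta,\xi)\ge0$. But that of $(t+q)^2/d(t)$ is
\[
\frac{2\big(b-q(1-q)\big)^2}{b^3}-\frac{q^2(\kappa-1)}{b^2}
=-\frac{q^2(\kappa-1)}{b^2}<0 .
\]
This contradiction proves the lemma.
\end{proof}

\begin{theorem}[\bf Lower bound for the Jacobian]\label{T:surface}
On a closed surface satisfying {\bf A3w}, every solution satisfies
$N(x,\nabla u(x))\ge\delta$, where $\delta>0$ depends only on $M$ and $\Lambda$.
\end{theorem}

\begin{proof}
It suffices to bound $j(x,\nabla u(x))$ below, and we may assume
$\cZ\ne\emptyset$. Near $\cZ$ define
\[
D=j-\frac{j_\theta^2}{6\mu},\qquad\bar D=D\circ\iota .
\]
These do not depend on the orientation. On $\cZ$, with
$\kappa=j_{\theta\theta}/\mu$, we have
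\begin{equation}\label{concave}
D_\theta=0,\quad D_\sigma=-\mu,\quad
D_{p^\perp p^\perp}=D_{\theta\theta}+D_\sigma
=-\mu\Big(1-\kappa+\frac{\kappa^2}3\Big)\le-\frac\mu4 .
\end{equation}

The same relations hold for $\bar D$. Indeed, constancy of the Wronskian gives
$j\circ\iota=j$. Where $j=0$, the reversed Jacobi function is $z(1-t)/\mu$, so
$\mu\circ\iota=1/\mu+O(|j|)$ near $\cZ$. Rotating $p$ moves $\gamma(1)$ with
velocity $j\dot\gamma(1)^\perp$ and rotates $\dot\gamma(1)$ at rate $-\mu$. Hence
$j_\theta=-\mu\,(j_\theta\circ\iota)+O(|j|)$. Altogether
\[
\bar D-D=O\big(|j|(|j|+|j_\theta|)\big).
\]
At a point of $\cZ$, this difference has zero differential, and it is
$O(|\theta|^3)$ along the fiber circle through the point. So \eqref{concave}
holds for $\bar D$.

By compactness and Lemma~\ref{L:angular}, there are $c_1>0$ and an
$\iota$-invariant neighborhood $\mathcal U$ of $\cZ$ with the following
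properties. On $\mathcal U\cap\I$ we have $j/6\le D\le j$. On $\mathcal U$ the
function $D$ is bounded in $C^2$, $|\partial D|\ge c_1$, and $D_{ee}\le-c_1$ for
unit $e\perp\partial D$; the same holds for $\bar D$. Choose $j_0>0$ with
$\Ib\cap\{j\le j_0\}\subset\mathcal U$.

Let $j_{\min}$ be the minimum of $j$ on the graph of $\nabla u$, and suppose that
$j_{\min}<j_0/6$. Minimize $D(x,\nabla u(x))$ over the compact set where
$j(x,\nabla u(x))\le j_0$. At a minimum point $x_0$ we have
$j\le6D\le6j_{\min}<j_0$. So the minimum is interior, and
$\cL[D(\cdot,\nabla u)]\ge0$ there.

The first order condition at $x_0$ gives $(\nabla^2u)\partial D=O(1)$. Thus in
the orthonormal basis $(\partial D/|\partial D|,e)$, every entry of $\nabla^2u$
is bounded except possibly $\nabla^2u(e,e)$. Since
$\tr\nabla^2u\ge\tr B-4\ge\det G/j-4$, that entry is at least $\det G/j-C$.
Therefore, for some $c_2>0$,
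\[
\dv_\rho\big[\partial D(\cdot,\nabla u)\big]=D_{ee}\,\nabla^2u(e,e)+O(1)\le C-c_2/j
\qquad\text{at }x_0 .
\]
The function $\bar D(\cdot,\nabla\bar u)=D(\cdot,\nabla u)\circ T^{-1}$ is
critical at $T(x_0)$, so the same bound holds for the other term in
Lemma~\ref{L:div}. Hence $0\le C-c_2/j$ at $x_0$, and $j_{\min}\ge c_2/(6C)$.
\end{proof}

\section{Regularity of optimal maps}\label{S:regularity}

\begin{proof}[\bf Proof of Theorem \ref{T:main}(2) and (3)]
Assume {\bf A3c}, or assume {\bf A3w} and one of the hypotheses of 3). We first
check that the gradient graph of every solution is tame, with a constant
depending only on $M$ and $\Lambda$. Under {\bf A3c} this is
Theorem~\ref{T:tame}(1). If all multiplicities are less than $n/2$, then the
$\lceil n/2\rceil$-th smallest eigenvalue of $N$ has a positive minimum $\delta$
on $\Ib$, and Theorem~\ref{T:tame}(2) applies. If $n=2$, combine
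Theorems~\ref{T:surface} and~\ref{T:tame}(2).

Theorem~\ref{T:C2} now gives $|\nabla^2u|\le C$. By Lemma~\ref{L:admissible},
each point $(x,p)$ of the graph of $\nabla u$ satisfies, with $y=\exp_xp$,
\[
c(\exp_xv,y)+c(\exp_x(-v),y)-2c(x,y)\ge-C|v|^2\qquad\text{for all }v\in T_xM .
\]
The points of $\Ib$ with this property form a compact set, which lies in $\I$ by
Lemma~\ref{L:CMS} and depends only on $M$ and $\Lambda$. This proves the two
quantitative assertions for solutions.

On this compact set $H$ is smooth. So $W$ is bounded above, and by \eqref{MA} it
is bounded below by a positive constant. Thus \eqref{MA} is uniformly elliptic
along $u$, and it is concave in $\nabla^2u$. The Evans--Krylov and Schauder
estimates \cite[Chapters 6 and 17]{GT} bound every derivative of $\nabla u$ in
terms of $M$ and the derivatives of $\log\rho$ and $\log\bar\rho$.

It remains to show that a solution exists. Put $\rho^t=(1-t)\bar\rho+t\rho$, and
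consider the set of $t\in[0,1]$ for which the pair $(\rho^t,\bar\rho)$ has a
solution with $\int u=0$. It contains $0$, with $u=0$. It is closed, because the
estimates above are uniform in $t$ and keep limits admissible.

To see that it is open, fix $0<\alpha<1$ and consider the operator
\[
(\varphi,k)\mapsto\cL\varphi-k,\qquad
\Big\{\varphi\in C^{2,\alpha}:\int\varphi=0\Big\}\times\R\to C^{\alpha}.
\]
It is Fredholm of index zero. If $\cL\varphi=k$, then evaluation at the extrema
of $\varphi$ gives $k=0$, and the strong maximum principle gives $\varphi=0$. So
the operator is invertible. For nearby $t$, the implicit function theorem
provides a constant $k$ and an admissible $u$ with
$\bar\rho(T)\det dT=e^k\rho^t$. By elliptic regularity $u$ is smooth. Since $T$
is a diffeomorphism, integration gives $k=0$.

Hence there is a solution at $t=1$. By Lemma~\ref{L:admissible}, the smooth
diffeomorphism $\exp\nabla u$ is the optimal map from $\rho$ to $\bar\rho$.
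\end{proof}

\section{Symmetric spaces are non-negatively cross-curved}\label{S:symmetric}
Let $M$ be complete and locally symmetric, with non-negative sectional curvature.
Its universal cover is the product of a Euclidean space and a symmetric space of
compact type. So, given $x\in M$, there is a Lie algebra
$\mathfrak g=\mathfrak k\oplus\mathfrak p$ with $\mathfrak p=T_xM$,
$[\mathfrak p,\mathfrak p]\subset\mathfrak k$ and
$[\mathfrak p,\mathfrak k]\subset\mathfrak p$. It carries an $\ad$-invariant
inner product extending the metric, and the curvature tensor is given by
$R(\eta,p)p=-[p,[p,\eta]]$; see \cite[Chapters IV and V]{H}. The operator
\[
A(p)=\sqrt{-1}\,\ad(p)
\]
is Hermitian on $\mathfrak g\otimes\mathbf C$ and depends linearly on $p$. We
express $H$ as a function of $A(p)$, and use the classical convexity of
resolvents which underlies the theory of matrix convex functions \cite{Kr}.

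\begin{theorem}[\bf Cross-curvature is a sum of squares]\label{T:symmetric}
For $(x,p)\in\I$, the operators $Y_k=\big(1-A(p)/(k\pi)\big)^{-1}$,
$k\in\mathbf Z\setminus\{0\}$, are positive definite, and
\begin{equation}\label{squares}
\fS(\eta,\xi)=\sum_{k\ne0}\frac{2}{k^2\pi^2}\,
\big|Y_k^{1/2}A(\xi)Y_k\eta\big|^2 .
\end{equation}
In particular $M$ is non-negatively cross-curved.
\end{theorem}

\begin{proof}
Since $\nabla R=0$, the Jacobi equation along $\exp_x(tp)$ reads
$J''+A(p)^2J=0$ on $\mathfrak p$, in a parallel frame. There are no conjugate
points for $0<t\le1$, so the eigenvalues of $A(p)^2$ on $\mathfrak p$ are less
than $\pi^2$. The map $\ad(p)$ sends an eigenvector of $A(p)^2$ in $\mathfrak k$
with nonzero eigenvalue to an eigenvector in $\mathfrak p$ with the same
eigenvalue. Therefore $\|A(p)\|<\pi$, and each $Y_k$ is positive definite.

Solving the Jacobi equation shows that $H=\cS^{-1}\cC$ is the restriction of
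$A(p)\cot A(p)$ to $\mathfrak p$. Euler's partial fraction expansion of the
cotangent gives
\[
A(p)\cot A(p)=1-\sum_{k\ge1}\big(Y_k+Y_{-k}-2\big).
\]
The series converges locally uniformly, with all derivatives, on
$\{\|A(p)\|<\pi\}$. Since $A$ is linear, the second derivative of $Y_k$ in the
direction $\xi$ is
\[
\frac2{k^2\pi^2}\,Y_kA(\xi)Y_kA(\xi)Y_k .
\]
Pairing with $\eta$ and summing over $k$ gives \eqref{squares}.
\end{proof}

At $p=0$, formula \eqref{squares} reduces to
$2\fS(\eta,\xi)=\frac43|[\xi,\eta]|^2$. This agrees with the relation between
cross-curvature and sectional curvature on the diagonal recorded in \cite{KM}.

\end{document}
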